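\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Rectifiability of Hessian measures]{Rectifiability of Hessian measures and removable sets for Lipschitz solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lipschitz solutions of the equation
$$F_k(u)=\mu \ \text{ in } \Omega\subseteq\R^n,$$
where $F_k$ is the $k$-Hessian operator, $1\le k\le n$, and $\mu$ is a nonnegative measure. We prove that the $(n-k)$-dimensional part of $\mu$ is rectifiable, and that its density is the volume of the subdifferential of $u$. If $\mu$ is Ahlfors regular of dimension $n-k$, it is uniformly rectifiable. We then establish the analogue of Vitushkin's conjecture for Hessian equations: a closed set of $\sigma$-finite $(n-k)$-dimensional measure is removable for Lipschitz solutions of $F_k(u)=0$ if and only if it is purely unrectifiable. Equations with natural growth terms and the complex Monge--Amp\`ere operator are also discussed.
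\end{abstract}

\keywords{Hessian measures, rectifiability, removable sets, natural growth terms, discrete Carleson measures}
\subjclass[2020]{Primary 35J60, 28A75. Secondary 31C45, 32W20, 42B37}

\maketitle

\section{Introduction}

\subsection{} This paper concerns the geometry of those measures for which a Hessian equation has a Lipschitz solution. Fix $n\ge2$ and $1\le k\le n$. Write $F_k(u)$ for the $k$-th elementary symmetric function of the eigenvalues of $D^2u$. Our model equation is
\begin{equation}\label{model}
F_k(u)=\mu\ \text{ in }\Omega,
\end{equation}
where $\Omega\subseteq\R^n$ is open, $u$ is $k$-convex, and $\mu=\mu_k[u]$ is the Hessian measure of Trudinger and Wang \cite{TW97, TW99}.

The size of solutions of (\ref{model}) is well understood. Labutin \cite{Lab02} showed that it is governed by the Wolff potential
\begin{equation}\label{wolff}
\mathbf{W}^r(d\mu)(x)=\int_0^r\Bigl(\frac{\mu(B(x,t))}{t^{n-2k}}\Bigr)^{1/k}\frac{dt}{t}.
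\end{equation}
On this basis Phuc and Verbitsky \cite{PV08} treated Lane--Emden equations. Jaye and Verbitsky \cite{JV12} found a capacity condition on the potential $\sigma$, along with exponential pointwise bounds, for the equation with natural growth
\begin{equation}\label{natural}
F_k(-u)=\sigma u^k+\omega .
\end{equation}

Here we ask which measures are compatible with a bound on the \emph{gradient}. If $u$ is Lipschitz, then locally
\begin{equation}\label{growthintro}
\mu(B(x,r))\le Cr^{n-k},
\end{equation}
so the critical dimension is $n-k$. Conversely, (\ref{growthintro}) gives $\mathbf{W}^r(d\mu)\le Cr$, whether $\mu$ lives on a plane or on a Cantor set. We will see that the equation tells these two cases apart, although the potential (\ref{wolff}) cannot.

\subsection{} Two classical theories suggest what to expect. Call a closed set $E\subset\R^n$ \emph{removable} if, for every open set $\Omega$, each locally Lipschitz function in $\Omega$ which is a $k$-convex solution of $F_k(u)=0$ in $\Omega\setminus E$ is such a solution in $\Omega$.

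When $k=1$ the operator is the Laplacian. A set of finite $(n-1)$-dimensional measure is then removable exactly when it is purely unrectifiable. This is the harmonic form of Vitushkin's conjecture. It was proved in the plane by David and Mattila \cite{DM00} (see \cite{Dav98} for analytic capacity), and in all dimensions by Nazarov, Tolsa and Volberg \cite{NTV14b}. The latter proof rests on their solution of the David--Semmes problem in codimension one \cite{NTV14a} and on work of Eiderman, Nazarov and Volberg \cite{ENV14}. Sets of infinite measure are treated in \cite{Tol21}. In higher codimension, a solution of the David--Semmes problem for Riesz transforms of Ahlfors regular measures has recently been announced in \cite{OAI26}. All of these results concern a linear singular integral of $\mu$. For $k\ge2$ the gradient of $u$ has no such representation.

The second theory is that of \emph{convex} functions. The set where the subdifferential of a convex function has dimension $k$ is $(n-k)$-rectifiable \cite{AAC92, Alb94}, and its Hessian measures can be computed on that set; see \cite{CH00}. This depends on the monotonicity of the gradient. More generally, if $u$ is $(k+1)$-convex, then $\mu_k[u]$ is the trace of a divergence-free matrix-valued measure, which places it in the setting of \cite{ADHR19}. Neither property is available in the natural class of $k$-convex functions.

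\subsection{A model theorem} Our results extend both theories to every $k$. The simplest to state is the following.

\begin{thm}\label{removable}
Let $1\le k\le n$, and let $E\subset\R^n$ be a closed set of $\sigma$-finite $\HH^{n-k}$ measure. Then $E$ is removable for Lipschitz solutions of $F_k(u)=0$ if and only if $E$ is purely $(n-k)$-unrectifiable.
\end{thm}

Behind it lies a structure theorem for the Hessian measure of an arbitrary Lipschitz $k$-convex function (Theorem \ref{structure}). Its quantitative form (Theorem \ref{carleson}) answers the David--Semmes question for Hessian measures in every codimension.

\begin{rem}[Concerning the range of $k$]
For $k=1$, Theorem \ref{removable} is essentially the theorem of \cite{DM00, NTV14b}, and for $k=n$ it is elementary. As far as we know, both implications are new when $2\le k\le n-1$. Our proof of removability uses no singular integrals, even for $k=1$, and does not rely on those papers.
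\end{rem}

We do not characterize removable sets of non-$\sigma$-finite measure, nor do we address the question on matching bounds in \cite[Problem 1.4]{JV12}. In view of \cite{Tol21}, the next step seems to be:

\begin{ques}
For $2\le k\le n-1$, describe all compact removable sets by means of a potential of Jones--Wolff type.
\end{ques}

\subsection{} The main tool is a fully nonlinear version of F. Riesz's rising sun lemma. Given a direction $e$ and a number $\lambda$, consider the largest $k$-convex function $w\le u$ with $\partial_ew\ge\lambda$. The expression $(\partial_ew-\lambda)F_k(w)$ vanishes where $w<u$. It is also a null Lagrangian, so its integral can be computed. This bounds the Hessian measure of the set $\{w=u\}$ from below. At each point of that set, $u$ grows at rate at least $\lambda$ in the direction $e$ \emph{at all smaller scales}. Information at a single scale is thus converted into subgradients of $u$, and subgradients give rectifiability.

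Several ingredients are borrowed. The regularity of envelopes is obtained by translating and averaging, as in Bedford and Taylor \cite{BT76}. Test functions and inf-convolutions come from the theory of viscosity solutions \cite{CIL92}, and measuring a contact set is the idea of the Alexandrov--Bakelman--Pucci estimate. Obstacle problems were applied to removability in \cite{KZ02}, and recently to weak type inequalities in \cite{OSS26}. To construct singular solutions we use the subharmonicity of Riesz kernels on planes (see \cite{HL13}), along with the classical theory of singular integrals on Lipschitz graphs.

\subsection{} The paper is organized as follows. Section \ref{statement} states the remaining results, and Section \ref{background} collects background material. The obstacle problem is solved in Section \ref{obstacle} and leads to the basic lower bound in Section \ref{lower}. Rectifiability is proved in Section \ref{rectsec}, and its quantitative form in Section \ref{carlsec}. In Section \ref{existence} we construct singular solutions and complete the proof of Theorem \ref{removable}. Section \ref{examples} contains examples, including equation (\ref{natural}), and Section \ref{complex} treats complex Hessian operators.

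\section{Main results}\label{statement}

\subsection{} Throughout the paper we put $s=n-k$. The upper density of a measure $\mu$ is
$$\Theta^*(\mu,x)=\limsup_{r\to0}r^{-s}\mu(B(x,r)).$$
For a locally Lipschitz function $u$, define the lower Dini derivative and the subdifferential by
$$\underline{D}_eu(x)=\liminf_{t\downarrow0}\frac{u(x+te)-u(x)}{t},$$
$$\partial u(x)=\{q\in\R^n:\ q\cdot e\le\underline{D}_eu(x)\text{ for all }e\in\R^n\}.$$
The set $\partial u(x)$ is compact and convex, and may be empty. We write $h_K(y)=\max_{q\in K}q\cdot y$ for the support function of a compact convex set $K$.

\begin{thm}[Structure]\label{structure}
Let $u$ be $k$-convex and locally Lipschitz in $\Omega$, and let $\mu=\mu_k[u]$. The set $\Sigma=\{x:\dim\partial u(x)=k\}$ is $s$-rectifiable, and for every Borel set $E\subset\Omega$,
\begin{equation}\label{formula}
\mu\bigl(\{x\in E:\Theta^*(\mu,x)>0\}\bigr)=\int_{E\cap\Sigma}\HH^k(\partial u(x))\,d\HH^{s}(x).
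\end{equation}
Moreover, for $\HH^s$-almost every $x\in\Sigma$,
\begin{equation}\label{cone}
u(x+y)=u(x)+h_{\partial u(x)}(y)+o(|y|)\quad\text{as }y\to0.
\end{equation}
\end{thm}

No lower density or doubling condition is assumed. Without the Lipschitz hypothesis, the theorem becomes a pointwise statement about blow-up of the slope.

\begin{cor}\label{slope}
Let $u$ be $k$-convex and continuous in $\Omega$. Let $E\subset\Omega$ be a purely $s$-unrectifiable Borel set of $\sigma$-finite $\HH^s$ measure. Then
$$\limsup_{y\to x}\frac{u(y)-u(x)}{|y-x|}=\infty\quad\text{for }\mu_k[u]\text{-almost every }x\in E.$$
\end{cor}

\subsection{} We turn to quantitative results. A \emph{wedge} is a function of the form $c+h_K(\cdot-y)$ with $\dim K=k$. For a cube $Q$ of side $\ell(Q)$, put
$$\gamma_u(Q)=\inf_{W}\ \frac{1}{\ell(Q)}\sup_{3Q}|u-W|,$$
where the infimum is over all wedges $W$.

\begin{thm}[Carleson condition]\label{carleson}
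Let $P$ be a dyadic cube, let $u$ be $k$-convex and $1$-Lipschitz in the interior of $3P$, and let $\mu=\mu_k[u]$. For $\eps>0$, let $\mathcal{B}$ be the family of dyadic cubes $Q\subset P$ such that
\begin{equation}\label{bad}
\mu(Q)\ge\eps\,\ell(Q)^s\quad\text{and}\quad\gamma_u(Q)\ge\eps .
\end{equation}
Then
$$\sum_{Q\in\mathcal{B}}\ell(Q)^s\le C(n,\eps)\,\mu(2P).$$
\end{thm}

\begin{cor}\label{UR}
Let $1\le k<n$, let $u$ be $k$-convex and Lipschitz in $\R^n$, and let $E=\supp\mu_k[u]$. Suppose there is $c_0>0$ with
$$\mu_k[u](B(x,r))\ge c_0r^s\quad\text{for all }x\in E\text{ and }0<r<\operatorname{diam}E.$$
Then $E$ is uniformly $s$-rectifiable in the sense of David and Semmes.
\end{cor}

\section{Preliminaries}\label{background}

\subsection{Notation} Hausdorff measures are normalized to agree with Lebesgue measure on planes. A set is \emph{$s$-rectifiable} if it is covered, up to an $\HH^s$-null set, by countably many Lipschitz graphs over $s$-planes. It is \emph{purely $s$-unrectifiable} if it meets each such graph in an $\HH^s$-null set. We abbreviate $B(0,r)$ to $B_r$, and write
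$$u_{x,r}(y)=\frac{u(x+ry)-u(x)}{r}.$$
A \emph{blow-up} of $u$ at $x$ is a locally uniform limit of $u_{x,r_j}$ with $r_j\to0$. The trace of a quadratic form $A$ on a subspace $W$ is denoted by $\tr_WA$.

\subsection{Notions of solution}\label{notions} For a symmetric matrix $A$, let $F_j(A)$ be the sum of its principal $j\times j$ minors. Let
$$\Gamma_k=\{A:F_j(A)>0\text{ for }1\le j\le k\}.$$
A continuous function is \emph{$k$-convex} if the Hessians of its mollifications lie in $\overline{\Gamma}_k$. This agrees with the viscosity definition. We use the following standard facts; see \cite{TW97, TW99}.

\begin{itemize}
\item[(H1)] $\Gamma_k$ is an open convex cone, and $F_k=0$ on its boundary. It contains every nonnegative matrix of rank at least $k$. If $A\in\Gamma_k$ and $\dim W=s+1$, then $\tr_WA>0$.
\item[(H2)] Being $k$-convex is a local property, preserved under maxima and locally uniform limits.
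\item[(H3)] Each continuous $k$-convex function $u$ has a locally defined nonnegative Radon measure $\mu_k[u]$, equal to $F_k(u)\,dx$ if $u\in C^{1,1}$. If $u_j\to u$ locally uniformly, then $\mu_k[u_j]\to\mu_k[u]$ weakly.
\end{itemize}

The scaling rule is $\mu_k[u_{x,r}](E)=r^{-s}\mu_k[u](x+rE)$. Together with (H3) and the Arzel\`a--Ascoli theorem, it shows that
\begin{equation}\label{growth}
\mu_k[u](B(x,r))\le C(n)L^kr^s\quad\text{if $u$ is $L$-Lipschitz in }B(x,2r).
\end{equation}
On functions of $k$ variables, $F_k$ is the Monge--Amp\`ere operator. Hence, if $K$ is $k$-dimensional and $\Pi$ is the $s$-dimensional subspace orthogonal to it, then
\begin{equation}\label{wedge}
\mu_k[h_K]=\HH^k(K)\,\HH^s|_{\Pi}.
\end{equation}

\begin{lem}\label{null}
Let $\phi$ be smooth, let $z\in C^{1,1}(\R^n)$ have compact support, and let $w=\phi+z$. For every $e\in\R^n$ and $\lambda\in\R$,
$$\int\bigl[(\partial_ew-\lambda)F_k(w)-(\partial_e\phi-\lambda)F_k(\phi)\bigr]\,dx=0.$$
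\end{lem}

\begin{proof}
After mollifying we may assume that $z$ is smooth. Put $w_t=\phi+tz$, and let $F^{ij}$ be the symmetric matrix of first derivatives of $F_k$ at $D^2w_t$. Since $F_k$ is a linear combination of minors, $\sum_j\partial_jF^{ij}=0$ (see \cite{Rei73}). The $t$-derivative of the integral, with $w_t$ in place of $w$, is therefore
$$\int\partial_ez\,F_k(w_t)+(\partial_ew_t-\lambda)F^{ij}\partial_{ij}z
=\int z\,\bigl[-\partial_e(F_k(w_t))+F^{ij}\partial_{ij}\partial_ew_t\bigr]=0.\qedhere$$
\end{proof}

\subsection{Contact slopes}

\begin{defn}
A continuous function $v$ has \emph{contact slope} $q$ at $x$ if there is a $C^2$ function $\phi$ such that $v-\phi$ has a local minimum at $x$, $\nabla\phi(x)=q$, and $D^2\phi(x)\in\Gamma_k$.
\end{defn}

As $\Gamma_k$ is open, we may always take $\phi$ to be a quadratic polynomial with
\begin{equation}\label{strict}
v(x)=\phi(x),\qquad v(y)\ge\phi(y)+\kappa|y-x|^2\ \text{ for $y$ near }x,
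\end{equation}
for some $\kappa>0$. We record two simple properties.
\begin{itemize}
\item[(S1)] If $v_j\to v$ locally uniformly and $v$ has contact slope $q$ at $x$, then for large $j$ the function $v_j$ has a contact slope $q_j$ at a point $x_j$, with $(x_j,q_j)\to(x,q)$.
\item[(S2)] If $v(0)=0$ and $v\ge h_K$ with $\dim K\ge k$, then every $q$ in the relative interior of $K$ is a contact slope of $v$ at $0$.
\end{itemize}
The first follows from (\ref{strict}). For the second, take $\phi(y)=q\cdot y+|\pi y|^2$, where $\pi$ is the orthogonal projection onto the subspace parallel to $K$.

\subsection{Densities and subdifferentials} Let $\mu$ be a Radon measure and $E$ a Borel set. The following facts are consequences of \cite[Theorem 6.9]{Mat95}.
\begin{itemize}
\item[(D1)] If $E$ has $\sigma$-finite $\HH^s$ measure, then $\Theta^*(\mu,\cdot)>0$ $\mu$-almost everywhere on $E$.
\item[(D2)] If $\Theta^*(\mu,\cdot)>0$ on $E$ and $\mu(E)=0$, then $\HH^s(E)=0$.
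\item[(D3)] If $\Theta^*(\mu,\cdot)<\infty$ on $E$ and $\HH^s(E)=0$, then $\mu(E)=0$.
\end{itemize}
The next lemma is well known (compare \cite{AAC92}). We include the proof since no convexity is assumed.

\begin{lem}\label{subdiff}
If $u$ is locally Lipschitz and $1\le m\le n$, then $\{x:\dim\partial u(x)\ge m\}$ is covered by countably many Lipschitz graphs over $(n-m)$-planes.
\end{lem}

\begin{proof}
Consider affinely independent rational vectors $q_0,\dots,q_m$, and let $V$ be the span of the $q_i-q_0$. Let $\delta>0$ be a rational number such that $\max_i|(q_i-q_0)\cdot h|\ge4\delta|h|$ for $h\in V$. For $j\in\mathbf{N}$, let $Z$ be the set of $x$ such that
$$u(y)\ge u(x)+q_i\cdot(y-x)-\delta|y-x|\quad\text{for all $i$ and all }|y-x|\le1/j.$$
Since $u$ is Lipschitz, $q\in\partial u(x)$ implies $u(y)\ge u(x)+q\cdot(y-x)-o(|y-x|)$. So the countably many sets $Z$ cover the set in question. If $x,y\in Z$ and $|x-y|\le1/j$, adding the inequalities at $x$ and at $y$ gives $|(q_i-q_0)\cdot(x-y)|\le2\delta|x-y|$. The projection of $x-y$ onto $V$ thus has length at most $|x-y|/2$. Hence $Z$ is locally contained in a Lipschitz graph over $V^\perp$.
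\end{proof}

\section{An obstacle problem with a gradient constraint}\label{obstacle}

Fix a polynomial $\phi$ of degree at most two, a unit vector $e$, a number $b\in(0,\infty]$, and a Lipschitz function $f$ on $\R^n$. Let $\mathcal{Z}$ be the class of locally Lipschitz functions $z$ on $\R^n$ such that
\begin{equation}\label{class}
z\le f,\qquad \partial_ez\ge-b\ \text{ a.e.},\qquad \phi+z\text{ is $k$-convex}.
\end{equation}

\begin{lem}\label{envelope}
If $\mathcal{Z}$ is not empty, then it has a largest element $z$, which is Lipschitz. Put $w=\phi+z$.

(i) If $z(x)<f(x)$ and $w$ has contact slope $q$ at $x$, then $q\cdot e\le\partial_e\phi(x)-b$. In particular, if $b=\infty$, then $w$ has no contact slopes in $\{z<f\}$.

(ii) If $f(x+h)+f(x-h)-2f(x)\le M|h|^2$ for all $x$ and $h$, then $z\in C^{1,1}(\R^n)$. In this case $\nabla w(x)$ is a contact slope at almost every $x$ where $F_k(w)>0$.
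\end{lem}

\begin{proof}
Let $z=\sup\mathcal{Z}$, and let $L$ be the Lipschitz constant of $f$. As $D^2\phi$ is constant, the last two conditions in (\ref{class}) are invariant under translations. So $\zeta\in\mathcal{Z}$ implies $\zeta(\cdot+h)-L|h|\in\mathcal{Z}$, and $z$ is $L$-Lipschitz. The class is closed under maxima. By compactness, $z$ is then a locally uniform limit of members of $\mathcal{Z}$, and so $z\in\mathcal{Z}$.

(i) Let $\psi$ be a test polynomial for $w$ at $x$, as in (\ref{strict}). If the conclusion fails, then $\partial_e(\psi-\phi)>-b$ near $x$. Replace $z$ in a small ball about $x$ by $\max(z,\psi-\phi+t)$. For small $t>0$ this gives a member of $\mathcal{Z}$ which exceeds $z$ at $x$, a contradiction.

(ii) The conditions (\ref{class}) are convex, so
$$\tfrac12\bigl(z(\cdot+h)+z(\cdot-h)-M|h|^2\bigr)\in\mathcal{Z}.$$
This function is at most $z$, whence $D^2z\le MI$ in the sense of distributions. Since also $\Delta z\ge-\Delta\phi$, the Hessian of $z$ is bounded. At almost every point, $w$ has a second order Taylor expansion with $D^2w\in\overline{\Gamma}_k$. If $F_k(w)>0$ there, then $D^2w\in\Gamma_k$, and $\nabla w$ is a contact slope.
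\end{proof}

As a first application, we show that a nonzero Hessian measure produces many contact slopes.

\begin{lem}\label{span}
Let $v$ be $k$-convex and locally Lipschitz in an open set $U$, with $\mu_k[v](U)>0$. Then $v$ has contact slopes in $U$. The subspace parallel to their affine hull contains the range of some matrix in $\Gamma_k$, and so has dimension at least $k$.
\end{lem}

\begin{proof}
Choose a ball $B=B(x_0,r)$ of positive measure with $3\overline{B}\subset U$. Replace $v$ by $\max\bigl(v,\min_{3\overline{B}}v+N(|x-x_0|-2r)\bigr)$ with $N$ large. This does not alter $v$ in $2B$, and it allows us to assume that $v$ is $k$-convex and $L$-Lipschitz in $\R^n$. For $t>0$, let
$$f_t(x)=\min_y\Bigl(v(y)+\frac{|x-y|^2}{2t}\Bigr).$$
This function is Lipschitz, satisfies the hypothesis of Lemma \ref{envelope}(ii), and lies between $v-L^2t/2$ and $v$. Let $w_t$ be its envelope with $\phi=0$ and $b=\infty$. Then $v-L^2t/2\le w_t\le v$. By (H3), the set $G=\{x\in B:F_k(w_t)>0\}$ has positive Lebesgue measure for small $t$.

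At almost every $x\in G$, the vector $q=\nabla w_t(x)$ is a contact slope of $w_t$, so $w_t(x)=f_t(x)$. If $y$ attains the minimum defining $f_t(x)$, then $|x-y|\le2Lt$ and
$$v(y+h)-v(y)\ge f_t(x+h)-f_t(x)\ge w_t(x+h)-w_t(x).$$
Thus $q$ is a contact slope of $v$ at $y\in2B$. Consequently $\nabla w_t$ maps almost all of $G$ into the affine hull of the contact slopes. At almost every point of $G$, the range of $D^2w_t$ then lies in the parallel subspace. Finally, a matrix with $F_k\ne0$ has rank at least $k$.
\end{proof}

\section{Lower bounds: a rising sun lemma for Hessian measures}\label{lower}

The following proposition is the principal estimate of the paper. Its hypothesis on $u$ involves one scale only, while its conclusion involves all smaller scales.

\begin{prop}\label{key}
Let a continuous function $v$ have contact slope $q$ at $x_0$. Let $e$ be a unit vector, let $\lambda<q\cdot e$, and let $L>0$. For every sufficiently small $\rho>0$ there are $\eps,c>0$ with the following property. If $u$ is $k$-convex and $L$-Lipschitz in $B(x_0,4\rho)$, and $|u-v|<\eps$ there, then the set
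$$S=\bigl\{x\in\overline{B}(x_0,\rho):\ u(x+te)\ge u(x)+\lambda t\ \text{ for all }0\le t\le\rho\bigr\}$$
satisfies $\mu_k[u](S)\ge c$.
\end{prop}

\begin{proof}
Take $x_0=0$, and let $\phi$ and $\kappa$ be as in (\ref{strict}). Put $A=D^2\phi$, and define $\delta>0$ by $q\cdot e=\lambda+4\delta$. Let $\rho$ be so small that (\ref{strict}) holds in $B_{4\rho}$, together with
\begin{equation}\label{phie}
\lambda+3\delta\le\partial_e\phi\le\lambda+5\delta .
\end{equation}
Fix $\chi\in C_0^\infty(B_\rho)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{\rho/2}$. Choose $\eps>0$ so that
\begin{equation}\label{epschoice}
A-4\eps D^2\chi\in\Gamma_k,\qquad 4\eps|\nabla\chi|\le3\delta,\qquad 16\eps\le\kappa\rho^2 .
\end{equation}
Finally, fix a ball $B'\subset B_\rho$ about the origin on which $v-\phi<2\eps$. None of these choices depends on $u$.

Suppose first that $u$ is smooth, and satisfies the hypotheses in $B_{3\rho}$. The function $g=u-\phi-3\eps$ is negative in $B'$, and $g\ge\kappa|x|^2-4\eps$. In particular $g\ge0$ in $B_{3\rho}\setminus B_{\rho/2}$. Let $f=\min(g,0)$ in $B_{3\rho}$ and $f=0$ elsewhere. Then $f\ge-4\eps\chi$, and $f$ satisfies the hypothesis of Lemma \ref{envelope}(ii).

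Apply that lemma with $b=3\delta$. By (\ref{epschoice}), $-4\eps\chi\in\mathcal{Z}$. Hence $-4\eps\chi\le z\le f\le0$, so $z$ has compact support in $B_\rho$. The set $D=\{z<0\}$ satisfies $B'\subset D\subset B_\rho$.

Let $w=\phi+z$ and $\lambda'=\lambda+2\delta$. The first and second derivatives of $z$ vanish almost everywhere outside $D$. Lemma \ref{null} and (\ref{phie}) therefore give
\begin{equation}\label{balance}
\int_D(\partial_ew-\lambda')F_k(w)\,dx=\int_D(\partial_e\phi-\lambda')F_k(A)\,dx\ge\delta F_k(A)|B'|.
\end{equation}
We split the left hand side into two parts. At almost every point of $D\cap\{z<f\}$ where $F_k(w)>0$, Lemma \ref{envelope} gives $\partial_ew\le\partial_e\phi-3\delta\le\lambda'$. So this part contributes at most zero. On $Z=D\cap\{z=f\}$ we have $w=u-3\eps$, so $\nabla w=\nabla u$ and $D^2w=D^2u$ almost everywhere on $Z$. It follows from (\ref{balance}) that
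$$\mu_k[u](Z)\ge c:=\frac{\delta F_k(A)|B'|}{L+|\lambda'|}.$$
In $B_{3\rho}$ we have $w\le u-3\eps$ and $\partial_ew\ge\partial_e\phi-3\delta\ge\lambda$. Thus, for $x\in Z$ and $0\le t\le\rho$,
$$u(x+te)-u(x)\ge w(x+te)-w(x)\ge\lambda t .$$
That is, $Z\subset S$.

For general $u$, apply this to mollifications $u_j\to u$, which satisfy the hypotheses in $B_{3\rho}$ for large $j$. Let $S_j$ be the corresponding sets. Every limit point of a sequence $x_j\in S_j$ belongs to the compact set $S$. So any compact neighbourhood $N\subset B_{3\rho}$ of $S$ contains $S_j$ for large $j$, and (H3) gives $\mu_k[u](N)\ge c$. It remains to let $N$ shrink to $S$.
\end{proof}

Taking $u=v$, we obtain:

\begin{cor}\label{support}
If a locally Lipschitz $k$-convex function $v$ has a contact slope at $x_0$, then $x_0\in\supp\mu_k[v]$.
\end{cor}

\section{Rectifiability: the proofs of Theorem \ref{structure} and Corollary \ref{slope}}\label{rectsec}

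\subsection{Contact slopes of blow-ups}

\begin{lem}\label{blowup}
Let $u$ be $k$-convex and locally Lipschitz, and let $\mu=\mu_k[u]$. For $\mu$-almost every $x$, every contact slope of every blow-up of $u$ at $x$ belongs to $\partial u(x)$.
\end{lem}

\begin{proof}
Let $e$ run over a countable dense set of unit vectors, and $\lambda$ over the rationals. The sets $T(e,\lambda)=\{\underline{D}_eu\ge\lambda\}$ are Borel. By Besicovitch's differentiation theorem and (\ref{growth}), $\mu$-almost every $x$ has the following property for all these pairs $(e,\lambda)$:
\begin{equation}\label{lebesgue}
x\notin T(e,\lambda)\quad\Longrightarrow\quad\mu\bigl(T(e,\lambda)\cap B(x,r)\bigr)=o(r^s).
\end{equation}
Fix such a point. Let $v=\lim u_{x,r_j}$ have contact slope $q$ at some point, and let $\lambda<q\cdot e$. Proposition \ref{key} applies to $u_{x,r_j}$ for large $j$. It gives constants $R$ and $c>0$ such that
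$$\mu\bigl(T(e,\lambda)\cap B(x,Rr_j)\bigr)\ge c\,r_j^s .$$
By (\ref{lebesgue}), $\underline{D}_eu(x)\ge\lambda$. Since $\underline{D}_eu(x)$ is continuous in $e$, we conclude that $q\in\partial u(x)$.
\end{proof}

\subsection{A rigidity lemma} Rectifiability already follows from Lemmas \ref{subdiff}, \ref{span} and \ref{blowup}. To identify the density we need to classify the blow-ups.

\begin{lem}\label{rigid}
Let $v$ be $k$-convex and Lipschitz in $\R^n$, with $v(0)=0$. Let $K$ be a compact convex set of dimension $k$. If $v\ge h_K$ and all contact slopes of $v$ lie in $K$, then $v=h_K$.
\end{lem}

\begin{proof}
After subtracting a linear function, we may assume that $0$ is in the relative interior of $K$. Let $V$ be the span of $K$ and $\Pi=V^\perp$. Write $x=x'+x''$ with $x'\in\Pi$ and $x''\in V$. Then $v\ge a|x''|$ for some $a>0$.

\emph{Step 1: $v=0$ on $\Pi$.} We may assume $k<n$. Let $y\in\Pi$. Choose $\psi\in C_0^\infty(\Pi)$ with $0\le\psi\le1$ and $\psi(0)>0$, such that $y$ is its only critical point in $\{\psi>0\}$. For large $N$, the Hessian of $\phi(x)=\psi(x')+N|x''|^2$ lies in $\Gamma_k$ everywhere. Let $0<t<a/(N+1)$, and consider $v-t\phi$ in the slab $\{|x''|\le1\}$. It is negative at $0$, and nonnegative where $|x''|=1$ or $\psi(x')=0$. So it has a negative interior minimum at a point $x_t$ with $\psi(x_t')>0$. The contact slope $t\nabla\phi(x_t)$ lies in $K\subset V$, which forces $x_t'=y$. Also
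$$a|x_t''|\le v(x_t)<t(N+1).$$
Letting $t\to0$, we get $v(y)=0$.

\emph{Step 2: behaviour at infinity.} Let $\theta\in V$ be a unit vector, and consider the half-space $H=\{x'+t\theta:x'\in\Pi,\ t>0\}$ of dimension $s+1$. By (H1), $v$ is subharmonic in $H$. By Step 1, $m(\theta)=\sup_Hv/t$ is finite. The function $g=m(\theta)t-v$ is nonnegative, superharmonic and Lipschitz in $H$, and vanishes on $\Pi$.

We claim that $g(Rx)/R\to0$ as $R\to\infty$. If not, there are $R_j\to\infty$ such that the functions $g(R_j\,\cdot)/R_j$ have a common positive lower bound on a fixed ball in $H$. By the comparison principle and Hopf's lemma, they are at least $ct$ on a fixed half-ball about the origin, with $c>0$ independent of $j$. Then $g\ge ct$ throughout $H$, contradicting the definition of $m(\theta)$.

\emph{Step 3.} By Step 2, $v_{0,R}$ converges locally uniformly, as $R\to\infty$, to the function $v_\infty(x)=m(x''/|x''|)|x''|$. Moreover $v\le v_\infty$. The limit is a $k$-convex function of $k$ variables, and so is convex. Being homogeneous of degree one, it equals $h_{K'}$ for a compact convex set $K'$ with $K\subset K'\subset V$. By (S2) and (S1), each point of the relative interior of $K'$ is a limit of contact slopes of the functions $v_{0,R}$. These are contact slopes of $v$. Hence $K'\subset K$, and $h_K\le v\le v_\infty=h_K$.
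\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $T=\{\Theta^*(\mu,\cdot)>0\}$. The set $\Sigma$ is Borel, and it is rectifiable by Lemma \ref{subdiff}. If $x\in\Sigma$, each blow-up at $x$ is at least $h_{\partial u(x)}$. It has nonzero Hessian measure, by (S2) and Corollary \ref{support}. Hence $\Sigma\subset T$.

If $x\in T$, some blow-up at $x$ has nonzero Hessian measure, by (H3). Lemmas \ref{span} and \ref{blowup} show that $\dim\partial u\ge k$ $\mu$-almost everywhere on $T$. The set $\{\dim\partial u>k\}$ is $\HH^s$-null by Lemma \ref{subdiff}, and so $\mu$-null by (D3). Thus $\mu(T\setminus\Sigma)=0$.

By Lemmas \ref{blowup} and \ref{rigid}, at $\mu$-almost every $x\in\Sigma$ the only blow-up is $h_{\partial u(x)}$. By (D2), this holds at $\HH^s$-almost every $x\in\Sigma$, which is (\ref{cone}). At these points, (H3) and (\ref{wedge}) give
$$\lim_{r\to0}\frac{\mu(B(x,r))}{\alpha_sr^s}=\HH^k(\partial u(x)),$$
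where $\alpha_s$ is the volume of the unit ball in $\R^s$. By (D3), $\mu|_\Sigma$ is absolutely continuous with respect to $\HH^s|_\Sigma$. As $\Sigma$ is rectifiable, the limit above is its Radon--Nikodym derivative. This proves (\ref{formula}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{slope}]
Let $B$ be a ball of radius $r$ with $2\overline{B}\subset\Omega$. For $x\in B$ and integers $L>r^{-1}\operatorname{osc}_{2B}u$, put
$$u_L(x)=\max_{y\in2\overline{B}}\bigl(u(y)-L|x-y|\bigr)=\max_{|h|\le r}\bigl(u(x+h)-L|h|\bigr).$$
Then $u_L\ge u$, and $u_L$ is Lipschitz and $k$-convex. By Theorem \ref{structure} and (D1), $\mu_k[u_L](E\cap B)=0$.

Let $Z\subset E\cap\{u_L=u\}$ be compact. The functions $\max(u,u_L-1/j)$ agree with $u$ near $Z$, and they converge uniformly to $u_L$. Hence $\mu_k[u](Z)\le\mu_k[u_L](Z)=0$. Every point of $B$ at which the upper limit is less than $\infty$ lies in one of the sets $\{u_L=u\}$, and the corollary follows.
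\end{proof}

\section{The discrete Carleson condition}\label{carlsec}

We now replace Besicovitch's theorem by a martingale estimate.

\begin{proof}[Proof of Theorem \ref{carleson}]
\emph{Step 1: reduction to finitely many types.} Let $Q_0$ be the unit cube centred at $0$. Let $\mathcal{K}$ be the set of $1$-Lipschitz $k$-convex functions $v$ on $\R^n$ with
$$v(0)=0,\qquad\mu_k[v](\overline{Q}_0)\ge\eps,\qquad\gamma_v(Q_0)\ge\eps.$$
It is compact under locally uniform convergence. Fix $v\in\mathcal{K}$, and let $K$ be the closed convex hull of its contact slopes. By Lemma \ref{span}, $\dim K\ge k$.

Suppose that $v(y+h)\ge v(y)+h_K(h)$ for all $y\in\supp\mu_k[v]$ and all $h$. Then $(q-q')\cdot(y-y')=0$ for all $q,q'\in K$ and all $y,y'$ in the support. By (D3), this forces $\dim K=k$. Lemma \ref{rigid} now shows that $v$ is a wedge, contrary to $\gamma_v(Q_0)\ge\eps$.

So there are a contact slope $q$, a point $y\in\supp\mu_k[v]$, a unit vector $e$, and numbers $t_0>0$ and $\lambda<q\cdot e$, such that
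$$v(y+t_0e)<v(y)+\lambda t_0 .$$
This inequality persists for points near $y$ and functions near $v$. By (H3), such functions give a definite Hessian mass to any fixed ball about $y$. Proposition \ref{key} also applies to them, with this $e$ and $\lambda$.

To express this in terms of $u$, define for $x\in2P$
$$\tau(x)=\inf\{t>0:\ x+te\in\operatorname{int}3P,\ u(x+te)<u(x)+\lambda t\},$$
with $\inf\emptyset=\infty$. We have found positive constants $R,\rho,c,\delta$, depending only on $v$, with the following property. Let $Q$ be a cube with centre $x_Q$ and side $\ell$, such that $B(x_Q,R\ell)\subset2P$ and $\sup_{B_R}|u_{x_Q,\ell}-v|<\delta$. Then:
\begin{itemize}
\item[(a)] $\mu(\{x\in B(x_Q,R\ell):\tau(x)\ge\rho\ell\})\ge c\,\ell^s$;
\item[(b)] there is a ball $B_Q\subset B(x_Q,R\ell)$ of radius $\rho\ell$ such that $\tau<R\ell$ on $B_Q$ and $\mu(\frac12B_Q)\ge c\,\ell^s$.
\end{itemize}
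Call such a cube \emph{of type $v$}. Finitely many of the neighbourhoods just described cover $\mathcal{K}$. By the Arzel\`a--Ascoli theorem and (H3), every $Q\in\mathcal{B}$ has one of these finitely many types, provided $\ell(Q)/\ell(P)$ is below a threshold depending on $n$ and $\eps$. The cubes above any such threshold are bounded in number, and each has $\ell(Q)^s\le\mu(P)/\eps$. It therefore suffices to sum over the small cubes of a single type.

\emph{Step 2: summation.} Fix an integer $N$, large in terms of $n$, $R$ and $\rho$. By the one-third trick, $B(x_Q,R\ell)$ lies in a cube $\widehat{Q}$ of side $2^N\ell$ from one of $2^n$ fixed shifted dyadic lattices. We may assume that the lattice is the same for all $Q$, and that $\widehat{Q}\subset2P$.

Let $\nu=\mu|_{2P}$. Let $\mathbf{E}_j$ be the conditional expectation in $L^2(\nu)$ with respect to the cubes of side $2^{-j}$ in this lattice. Let $f_j$ be the indicator function of $\{\tau\ge\rho2^{-j}\}$, so that $f_j$ increases with $j$.

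Suppose $\ell(Q)=2^{-j}$. By (a) and (\ref{growth}), $\mathbf{E}_{j-N}f_j\ge c'>0$ on $\widehat{Q}$. By (b), $f_{j-N}=0$ on $B_Q$, and so $\mathbf{E}_{j+N}f_{j-N}=0$ on $\frac12B_Q$. For fixed $j$ the balls $B_Q$ have bounded overlap. Hence, with norms taken in $L^2(\nu)$,
\begin{align*}
\sum_Q\ell(Q)^s&\le C\sum_j\|\mathbf{E}_{j-N}f_j-\mathbf{E}_{j+N}f_{j-N}\|^2\\
&\le 2C\sum_j\|f_j-f_{j-N}\|^2+2C\sum_j\|(\mathbf{E}_{j+N}-\mathbf{E}_{j-N})f_{j-N}\|^2 .
\end{align*}
The first sum is at most $N\mu(2P)$. For the second, put $a_j=\|\mathbf{E}_jf_j\|^2\in[0,\mu(2P)]$. By orthogonality and monotonicity, its $j$-th term equals
$$\|\mathbf{E}_{j+N}f_{j-N}\|^2-a_{j-N}\le a_{j+N}-a_{j-N}.$$
These bounds telescope to at most $2N\mu(2P)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{UR}]
We may assume that $u$ is $1$-Lipschitz. By (\ref{growth}), $\mu=\mu_k[u]$ is Ahlfors regular. For $\delta>0$, call $(x,r)\in E\times(0,\operatorname{diam}E)$ \emph{flat} if there is an $s$-plane $\Pi$ such that $E\cap B(x,r)$ lies within $\delta r$ of $\Pi$, and $\Pi\cap B(x,r)$ lies within $\delta r$ of $E$. By the bilateral weak geometric lemma \cite[Theorem I.2.4]{DS93}, it suffices to prove that $d\mu(x)\,dr/r$, restricted to the pairs which are not flat, is a Carleson measure for every $\delta$.

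Given $(x,r)$, choose a dyadic cube $Q$ meeting $B(x,r)$, with $8r\le\ell(Q)<16r$ and $\mu(Q)\ge c\,\ell(Q)^s$. Then $B(x,2r)\subset2Q$. We claim that $(x,r)$ is flat if $\gamma_u(Q)$ is small enough in terms of $n$, $c_0$ and $\delta$. Otherwise, rescale a sequence of counterexamples so that $Q=Q_0$, and pass to a limit $v$. In $3Q_0$ the function $v$ is a uniform limit of wedges. By (H3) and (\ref{wedge}), $\mu_k[v]$ is there a positive multiple of $\HH^s$ on a plane. The lower regularity bound implies that the supports converge to this plane in $2Q_0$, a contradiction.

So every pair which is not flat gives a cube satisfying (\ref{bad}), for a fixed $\eps$, with $x\in2Q$ and $r$ comparable to $\ell(Q)$. Theorem \ref{carleson} completes the proof.
\end{proof}

\section{Existence of singular solutions: the proof of Theorem \ref{removable}}\label{existence}

\subsection{From supersolutions to solutions} A function with no contact slopes is a viscosity supersolution of $F_k(u)=0$. The next lemma shows that it is enough to construct a supersolution with the required singularity.

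\begin{lem}\label{supertosol}
Let $E$ be closed, and let $f$ be Lipschitz near $x_0$. Suppose that $f$ has a contact slope at $x_0$, and has none at points outside $E$. Then there is a Lipschitz $k$-convex function in a ball about $x_0$ whose Hessian measure is nonzero and supported in $E$.
\end{lem}

\begin{proof}
Choose $\phi$ so that (\ref{strict}) holds for $f$ in $B(x_0,2\rho)$. Apply Lemma \ref{envelope} with $b=\infty$ to the obstacle which equals $\min(f-\phi,\kappa\rho^2)$ in this ball and $\kappa\rho^2$ outside it. Since $0\in\mathcal{Z}$, we have $\phi\le w\le f$ near $x_0$. So $w$ has a contact slope at $x_0$, and $x_0\in\supp\mu_k[w]$ by Corollary \ref{support}.

Let $B$ be a ball about $x_0$ in which $f-\phi<\kappa\rho^2$. If $w$ has a contact slope at $x\in B$, then $w(x)=f(x)$ by Lemma \ref{envelope}(i). So $f$ has a contact slope at $x$, and $x\in E$. By Lemma \ref{span}, $\mu_k[w](B\setminus E)=0$.
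\end{proof}

\subsection{Purely unrectifiable sets are removable} Let $E$ be as in Theorem \ref{removable} and purely unrectifiable. By Theorem \ref{structure} and (D1),
\begin{equation}\label{nullset}
\mu_k[w](E)=0\quad\text{for every locally Lipschitz $k$-convex function }w.
\end{equation}
Let $u$ be locally Lipschitz in $\Omega$ and a solution in $\Omega\setminus E$.

Suppose $k\ge2$, so that $\HH^{n-1}(E)=0$. Given $0\le\psi\in C_0^\infty(\Omega)$, there are smooth functions $0\le\chi_j\le1$ which vanish near $E\cap\supp\psi$ and satisfy $\|1-\chi_j\|_{W^{1,1}}\to0$. The matrices $-\int\nabla u\otimes\nabla(\psi\chi_j)$ lie in $\overline{\Gamma}_k$. Hence so does their limit $-\int\nabla u\otimes\nabla\psi$. Thus $u$ is $k$-convex in $\Omega$, and $\mu_k[u]=0$ by (\ref{nullset}).

If $k=1$, then Lemma \ref{supertosol} and (\ref{nullset}) show that neither $u$ nor $-u$ has a contact slope in $\Omega$. So $u$ is harmonic.

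\subsection{Riesz potentials on Lipschitz graphs} Now suppose that $E$ is not purely unrectifiable. If $k=n$, then $E$ contains a point $x_0$, and $|x-x_0|$ is a singular solution. So let $s\ge1$. After a rotation, there is a compact set $E_0\subset E$ of positive $\HH^s$ measure in the graph $S$ of a Lipschitz map $g:\R^s\to\R^k$. Let $m$ be the image of Lebesgue measure under $y\mapsto(y,g(y))$. From now on constants may depend on $g$.

Let $G(x)=|x|^{1-s}/(1-s)$ if $s>1$, and $G(x)=\log|x|$ if $s=1$. For a compactly supported measure $\xi$, put
$$U^\xi=G*\xi,\qquad R_r\xi(x)=\int_{|x-y|>r}\frac{x-y}{|x-y|^{s+1}}\,d\xi(y),\qquad R_*\xi=\sup_{r>0}|R_r\xi|.$$
We quote three classical facts. The first two follow from the $L^2$ boundedness of singular integrals on Lipschitz graphs \cite{CMM82}, by the weak $(1,1)$ inequality and its dualization \cite{DO82}; see \cite{Chr90, Tol14}. The third is Dorronsoro's theorem \cite{Dor85}.
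\begin{itemize}
\item[(R1)] If $\xi$ is a finite measure, then $R_*\xi<\infty$ $m$-almost everywhere.
\item[(R2)] Each compact subset of $S$ of positive $m$-measure supports a nonzero measure $\nu$ with $0\le\nu\le m$ and $R_*\nu$ bounded on $\R^n$.
\item[(R3)] Let $\beta(y,t)^2=\inf_a t^{-s-2}\int_{B(y,t)}|g-a|^2$, the infimum being over affine maps $a$. Then $\beta$ is bounded, and $\int_{B(y_0,r)}\int_0^r\beta(y,t)^2\frac{dt}{t}\,dy\le Cr^s$ for all $y_0$ and $r$.
\end{itemize}

Suppose that $\xi(B(x,r))\le Cr^s$ for all balls, and put $\xi_{x,r}(A)=r^{-s}\xi(x+rA)$. Then $U^\xi$ is continuous, and
\begin{equation}\label{expansion}
\begin{split}
(U^\xi)_{x,r}(h)&-R_r\xi(x)\cdot h\\
&=\int\bigl[G(h-y)-G(y)+\mathbf{1}_{\{|y|>1\}}\nabla G(y)\cdot h\bigr]\,d\xi_{x,r}(y).
\end{split}
\end{equation}
The integrand is $O(|y|^{-s-1})$ at infinity, and its singularities are of order less than $s$. So the right hand side is bounded and equicontinuous on compact sets of $h$, uniformly in $x$ and $r$. If $\xi_{x,r}\to c\,\HH^s|_\Pi$ weakly for a subspace $\Pi$, it converges to $c\,c_s\dist(h,\Pi)$, where $c_s>0$.

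The link with Hessian equations is the identity
\begin{equation}\label{trace}
\tr_WD^2G(x)=(s+1)\frac{\dist(x,W)^2}{|x|^{s+3}}\qquad\text{if }\dim W=s+1.
\end{equation}
By (H1), it shows that the potential of a measure on an $s$-plane is a supersolution off the support. On a curved graph there is an error, which is quadratic in $\beta$. We remove it by subtracting a second potential.

\begin{lem}\label{correction}
There is a compactly supported, absolutely continuous measure $\eta\ge0$, with $\eta(B(x,r))\le Cr^s$ for all balls, which has the following property. If $0\le\nu\le m|_{E_0}$, then $U^\nu-U^\eta$ has no contact slope at any point $x\notin\supp\nu$ with $\dist(x,E_0)<1$.
\end{lem}

\begin{proof}
If $k=1$, take $\eta=0$. Let $k\ge2$, so that $D^2G$ is locally integrable. Use the coordinates $x=(y,g(y)+z)$, and put
$$b(y,t)=\sum_{j\ge0}2^{-j/2}\beta(y,2^jt)^2,\qquad d\eta=M\,\frac{b(y,4|z|)}{|z|^k}\,dy\,dz\ \text{ in }B_R.$$
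Here $M$ and $R$ are large constants, and $\eta=0$ outside $B_R$. Both bounds in (R3) hold with $b$ in place of $\beta^2$, and they give the growth estimate for $\eta$.

Let $\dist(x,E_0)<1$ and $t=|z|>0$. Let $a$ attain the infimum in $\beta(y,t)$. Choose $W$, of dimension $s+1$, so that $x+W$ contains the graph of $a$. Comparing best approximations at consecutive scales, we see that the $L^2$ mean of $|g-a|$ on $B(y,2^jt)$ is at most $C2^jt\sum_{i=0}^j\beta(y,2^it)$. By (\ref{trace}),
\begin{equation}\label{upper}
\Lambda(x):=\min_{W'}\tr_{W'}D^2U^\nu(x)\le C\int\frac{|g(y')-a(y')|^2}{(t+|y-y'|)^{s+3}}\,dy'\le C\,\frac{b(y,t)}{t},
\end{equation}
the minimum being over subspaces of dimension $s+1$.

On the other hand, $b(y,t)\le Cb(y',4t')$ whenever $|y-y'|\le t$ and $t/2\le t'\le2t$. So the density of $\eta$ is at least $cMb(y,t)t^{-k}$ on a ball $B(x,ct)$. Since $s+1<n$, the identity (\ref{trace}) gives
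$$\int\tr_{W'}D^2G(x-x')\,d\eta(x')\ge cM\,\frac{b(y,t)}{t}\quad\text{for every }W'.$$
Choose $M$ so that this exceeds the bound in (\ref{upper}). Then $\tr_{W'}D^2U^\eta\ge\Lambda$ in the sense of distributions, for every $W'$, in the region under consideration.

Suppose now that $U^\nu-U^\eta-\phi$ has a local minimum at a point $x$ of this region, with $D^2\phi(x)\in\Gamma_k$. Near $x$, the function $U^\nu$ is smooth and $\Lambda$ is continuous. Let $W'$ attain the minimum defining $\Lambda(x)$. By (H1), in a neighbourhood of $x$,
$$\tr_{W'}D^2(U^\nu-U^\eta-\phi)\le\tr_{W'}D^2U^\nu-\Lambda-\tr_{W'}D^2\phi\le-c<0.$$
So our function is strictly superharmonic on $x+W'$ near $x$, a contradiction.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{removable}} By (R1), there is a compact set $E_1\subset E_0$ with $m(E_1)>0$ on which $R_*\eta$ is bounded. Let $\nu$ be the measure on $E_1$ given by (R2), and put $f=U^\nu-U^\eta$. By (\ref{expansion}), there is $L$ such that
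\begin{equation}\label{pointlip}
|f(x)-f(x')|\le L|x-x'|\quad\text{for all }x'\in E_1\text{ and }x\in\R^n .
\end{equation}

At $\nu$-almost every $x$, the measures $\nu_{x,r}$ converge to a positive multiple of $\HH^s$ on the tangent plane $\Pi$ of $S$. Also $\eta_{x,r}\to0$, since $\eta\perp m$. By (\ref{expansion}), $f$ has a blow-up at $x$ of the form $q\cdot h+c\dist(h,\Pi)$ with $c>0$. This is a wedge. By (S2) and (S1), $f$ has a contact slope at some point $x_0$ near $x$. Lemma \ref{correction} shows that $x_0\in E_1$. Let $\phi$ be a test polynomial there, with $\phi(x_0)=f(x_0)$. Note that $|\nabla\phi(x_0)|\le L$.

To obtain a Lipschitz function, put
$$\tilde f(x)=\min_{|x'-x_0|\le1}\bigl(f(x')+2L|x-x'|\bigr),\qquad|x-x_0|<1/4 .$$
By (\ref{pointlip}), $\tilde f(x_0)=f(x_0)$, and any minimizer $x'$ satisfies $|x'-x_0|\le4|x-x_0|$. Near $x_0$ we have $f\ge\phi$, and $\phi$ is $2L$-Lipschitz. Hence $\tilde f\ge\phi$ near $x_0$, and $\tilde f$ has a contact slope at $x_0$.

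Suppose that $\tilde f$ has a contact slope at $x$, and let $x'$ be a minimizer. Then $f(x'+h)-f(x')\ge\tilde f(x+h)-\tilde f(x)$ for small $h$. So $f$ has a contact slope at $x'$, and $x'\in E_1$. Minimality and (\ref{pointlip}) now force $x=x'\in E_1$.

Thus Lemma \ref{supertosol} applies to $\tilde f$, and $E$ is not removable. \qed

\section{Examples}\label{examples}

\subsection{Equations with natural growth terms} Let $u$ be a positive continuous solution of (\ref{natural}). This means that $-u$ is $k$-convex and $\mu_k[-u]=u^k\sigma+\omega$. Corollary \ref{slope} gives at once:

\begin{prop}\label{naturalprop}
If $E$ is a purely $s$-unrectifiable Borel set of $\sigma$-finite $\HH^s$ measure, then
$$\limsup_{y\to x}\frac{u(x)-u(y)}{|x-y|}=\infty\quad\text{for }(\sigma+\omega)\text{-almost every }x\in E.$$
\end{prop}

For instance, let $k<n/2$, and let $E$ be the product of $n$ copies of a self-similar Cantor set of dimension $s/n$. It is Ahlfors $s$-regular. It is purely unrectifiable, since its projections onto all coordinate $s$-planes are null. Take $\sigma=\omega=\eps\HH^s|_E$. The Wolff potentials of these measures are bounded, so for small $\eps$ the results of \cite[Section 9]{JV12} provide a bounded solution of (\ref{natural}). Yet no positive solution is Lipschitz near any point of $E$, however small $\eps$ is.

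\subsection{Sharpness of the structure theorem} For convex functions, the set $\Sigma$ is covered up to a null set by $C^2$ submanifolds \cite{Alb94}. No such improvement holds for $k$-convex functions with $k<n$, since the graph $S$ in Section \ref{existence} was arbitrary.

The restriction to points of positive density is also needed. Let $f$ be a primitive of the Cantor function, and let $u=f(x_1)+\dots+f(x_k)$. Then $u$ is convex and Lipschitz, and $\mu_k[u]$ is a nonzero singular measure whose $s$-density vanishes everywhere.

\section{A complex analogue: the Monge--Amp\`ere operator}\label{complex}

Let $\R^n=\mathbf{C}^d$ and $1\le k\le d$. A continuous function is \emph{$k$-subharmonic} if the first $k$ elementary symmetric functions of the eigenvalues of the complex Hessians of its mollifications are nonnegative. For $k=d$ these are the plurisubharmonic functions. Such a function has a Hessian measure
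$$\mu=(dd^cu)^k\wedge(dd^c|z|^2)^{d-k},$$
and properties (H2) and (H3) hold, up to a normalizing constant \cite{BT76, Blo05}.

\begin{thm}\label{complexthm}
Let $u$ be $k$-subharmonic and locally Lipschitz. On the set where its upper $(2d-k)$-density is positive, $\mu$ is concentrated on a $(2d-k)$-rectifiable set, and is absolutely continuous with respect to $\HH^{2d-k}$. At $\mu$-almost every point of this set, the normal space $V$ is totally real: $V\cap iV=\{0\}$.
\end{thm}

\begin{proof}
For a real symmetric matrix $A$, let $F(A)$ be the $k$-th symmetric function of the eigenvalues of its Hermitian part. Let $\Gamma$ be the set where the first $k$ of these functions are positive. Then $\Gamma$ is an open convex cone containing the positive definite matrices. Its elements have positive trace, and $F$ vanishes on $\partial\Gamma$. By the Cauchy--Binet formula, $F$ is a linear combination of $k\times k$ minors of $A$.

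These facts, with (H2) and (H3), are all that was used in (\ref{growth}), in Lemmas \ref{null}, \ref{envelope}, \ref{span} and \ref{blowup}, and in Proposition \ref{key}. Hence, at $\mu$-almost every point $x$ of positive upper density, the subspace $V$ parallel to $\partial u(x)$ contains the range of a matrix $A\in\Gamma$. By Lemma \ref{subdiff} and (D3), these points form a rectifiable set, on which $\mu\ll\HH^{2d-k}$ and $\dim V=k$ almost everywhere.

At almost every point of a rectifiable set, the Lipschitz function $u$ is differentiable along the tangent plane. All elements of $\partial u(x)$ then have the same tangential component, so $V$ is the normal space. The Hermitian part of $A$ has complex rank at least $k$, and its range lies in $V+iV$. Thus $V+iV$ has real dimension $2k$, which means that $V\cap iV=\{0\}$.
\end{proof}

In particular, suppose that a compact set in $\mathbf{C}^d$ has $\sigma$-finite $\HH^d$ measure and a Lipschitz pluricomplex Green function. Then its equilibrium measure is concentrated on a $d$-rectifiable set with totally real tangent planes.

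\end{document}
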